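\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[A Sharp Affine Sobolev Principle for Real Varieties]{A Sharp Affine
Sobolev Principle for Real Varieties of Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An affine Sobolev inequality is proved in which parallel lines are replaced by
an arbitrary family of $k$-dimensional real subvarieties of a compact K\"ahler
manifold. Its constant depends only on the two dimensions and on the degree of
the manifold. The constant is optimal, in every codimension, on $\R^n$ and on
hypersurfaces of every degree. The proof rests on a Calabi--Yau theorem for
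Finsler metrics on totally real submanifolds. Both the sharp $k$-plane
transform inequality and an endpoint Kakeya--Brascamp--Lieb inequality for
varieties, with an explicit constant, are consequences.
\end{abstract}
\maketitle

\section{Introduction}

The Sobolev inequality controls a function by its behaviour along lines. Its
affine forms, due to Zhang \cite{Zhang99}, Lutwak, Yang, and Zhang
\cite{LYZ02}, and Haberl, Schuster, and Xiao \cite{HSX}, are sharp and
stronger than the Euclidean one. Their proofs share a principle, isolated in
\cite{LYZ06}: no norm is fixed in advance. Instead, a Minkowski problem is
solved to find the convex body best adapted to the data, and an affine
isoperimetric inequality is applied to that body. These results concern lines,
and the same directions are used at every point of $\R^n$.

Once the directions vary from point to point, the question becomes one of
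Kakeya type, and even the existence of a finite constant is a deep fact. For
lines it is Guth's endpoint multilinear Kakeya theorem \cite{Guth} (see also
\cite{BCT,CV}). R.~Zhang \cite{RZhang} and Zorin-Kranich \cite{ZK} extended
this theorem to planes and algebraic varieties of any dimension, and
nonalgebraic families are treated in \cite{Curved}. The arguments of
\cite{Guth,CV,RZhang,ZK} are topological and give unspecified constants.
Optimal constants have been found by other methods for two related problems:
the $k$-plane transform inequality, by Christ \cite{Christ} and Drouot
\cite{Drouot}, and the discrete joints problem, by Yu and Zhao \cite{YZ}.

In this article we show that the principle of the best adapted convex body
survives, with no loss in the constant, for varying and curved subvarieties of
every dimension in a curved ambient space. A whole field of convex bodies has
to be chosen, and a complex Monge--Amp\`ere equation takes over the role of
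the Minkowski problem.

Let $1\le k\le n-1$. We write $V_k$ for $k$-dimensional volume, $V=V_n$, and
$W|E$ for the orthogonal projection of a set $W$ onto a subspace $E$. For a
finite Borel measure $\nu$ on the Grassmannian of $k$-dimensional subspaces of
a Euclidean $n$-space, define its \emph{affine mass} by
\begin{equation}\label{defLambda}
\Lambda_k(\nu)=\inf_W\ V(W)^{-k/n}\int V_k(W|E)\,d\nu(E),
\end{equation}
where $W$ ranges over all convex bodies. It measures both the size of $\nu$
and the transversality of the subspaces which carry it.

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of complex
dimension $n$, and $\deg X=\int_X\omega^n$. We fix a \emph{maximally real}
submanifold $M\subset X$, that is, a real analytic, totally real, embedded
submanifold of dimension $n$. Equivalently, each point of $M$ lies in a
holomorphic chart in which $M$ becomes $\R^n$. A \emph{real $k$-variety} is a
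$k$-dimensional real analytic embedded submanifold $S$ of $M$, together with a
closed analytic set $Z\subset X$ of pure complex dimension $k$ whose regular
part contains $S$. Its degree is $\deg S=\int_Z\omega^k$. The basic example is
$M=\R^n\subset\CP^n$, with the Fubini--Study form normalized by
$\deg\CP^n=1$. Here $\deg S$ is the usual degree of $Z$, and $k$-planes have
degree one.

Give $M$ any Riemannian metric, with volume element $dx$. Let $(S_a)_{a\in\A}$
be a family of real $k$-varieties and let $\mu$ be a measure on $\A$. A
\emph{direction field} of the family consists of finite Borel measures $\nu_x$
on the Grassmannians of $k$-dimensional subspaces of $T_xM$, depending Borel
measurably on $x$, such that
\begin{equation}\label{field}
\int_M\int F(x,E)\,d\nu_x(E)\,dx\le
\int_{\A}\int_{S_a}F(x,T_xS_a)\,d\Hm^k(x)\,d\mu(a)
\end{equation}
for all Borel functions $F\ge0$. Thus $\nu_x$ records the tangent spaces of
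the varieties through $x$. Integrals over $\A$ are understood as upper
integrals.

Our main result reads as follows.

\begin{theorem}\label{main}
If $(\nu_x)$ is a direction field of a family of real $k$-varieties, then, for
every Borel function $f$ on $M$,
\begin{equation}\label{mainineq}
\big\|f\,\Lambda_k(\nu_x)\big\|_{\frac{n}{n-k}}\le
\frac1{k!}\left(\frac{n!}{\deg X}\right)^{k/n}
\int_{\A}\deg S_a\,\sup_{S_a}|f|\,d\mu(a).
\end{equation}
In $\R^n$, equality holds for $f=1$ and the intersections of $n-k$ independent
random hyperplanes whose common distribution has a continuous, compactly
supported density. For every $d\ge1$, equality is also attained, with both
sides positive and finite, on a smooth hypersurface $X\subset\CP^{n+1}$ of
degree $d$.
\end{theorem}

No transversality or curvature assumption is made. Because the infimum in
\eqref{defLambda} runs over all convex bodies, the inequality does not depend
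on the Riemannian metric. In $\R^n$ it is therefore invariant under affine,
and even projective, transformations. Note that the extremals in
Theorem~\ref{main} form an infinite-dimensional family.

The geometric core of Theorem~\ref{main} is the following existence theorem.
We identify $T_x^*M$ with $T_xM$ by means of the metric.

\begin{theorem}\label{CY}
Let $g\ge0$ be a continuous, compactly supported function on $M$ with
$n!\int_Mg\,dx<\deg X$. Then there are nonempty compact convex sets
$W_x\subset T_x^*M$, depending continuously on $x\in M$, such that
$V(W_x)\ge g(x)$ for all $x$, and
\begin{equation}\label{degbound}
\int_SV_k(W_x|T_xS)\,d\Hm^k(x)\le\frac{\deg S}{k!}
\end{equation}
for every $k$ and every real $k$-variety $S$.
\end{theorem}

The sets $W_x$ are the dual unit balls of a possibly degenerate Finsler
metric, and the integral in \eqref{degbound} is, up to normalization, the
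Holmes--Thompson volume of $S$. So the volume density can be prescribed at
will, while all real subvarieties obey the bound given by their degree.
Theorem~\ref{CY} plays the part of Guth's visibility lemma \cite{Guth}. By the
equality cases in Theorem~\ref{main}, its constants cannot be improved.

Several ideas in the proof come from elsewhere. The passage from
Theorem~\ref{CY} to Theorem~\ref{main} is Guth's duality argument, studied in
general in \cite{CHV}. That a Monge--Amp\`ere measure on $\R^n$ has the volume
of a convex body as its density goes back, for extremal functions, to Bedford
and Taylor \cite{BT86} and Baran \cite{Baran}; see also \cite{BLMR,BLMP}.
Prescribing a Monge--Amp\`ere measure in order to bound intersection numbers
is a method of Demailly \cite{Dem93}. Our averaging over real translations has
a counterpart in \cite{RZhang}, and our gluing is Richberg's \cite{Richberg}.
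The extremals come from Busemann's construction of metrics from measures on
hyperplanes.

Applications are given in Section~6. Combining Theorem~\ref{main} with the
affine quermassintegral inequality of Milman and Yehudayoff \cite{MY} extends
the theorem of Christ and Drouot from planes to arbitrary families of
varieties. Combining Theorem~\ref{CY} with the Brascamp--Lieb inequality gives
an estimate of the type proved by R.~Zhang and Zorin-Kranich, with an explicit
constant and a gain in $\deg X$. We do not claim that this multilinear
constant is optimal, and we do not classify all extremals of
\eqref{mainineq}. Here is the simplest special case of Theorem~\ref{main}.

\begin{corollary}\label{slabs}
Let $T_i=A_i+E_i$ be finitely many slabs in $\R^n$, where $E_i$ is a
$k$-dimensional subspace and $A_i\subset E_i^\perp$ is a Borel set. If
$c_i>0$, then
\[
\Big\|\Lambda_k\Big(\sum_ic_i1_{T_i}(x)\,\delta_{E_i}\Big)\Big\|_{\frac n{n-k}}
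\le\frac{(n!)^{k/n}}{k!}\sum_ic_iV_{n-k}(A_i).
\]
The constant is best possible for all $n$ and $k$.
\end{corollary}

\section{Background material}

We begin with some facts about convex sets, for which \cite{Schneider} is a
general reference. The support function of a nonempty compact convex set $W$
is $h(W,y)=\max\{w\cdot y:w\in W\}$. A convex body is such a set with nonempty
interior, and $\kappa_n$ is the volume of the Euclidean unit ball. By the
Brunn--Minkowski inequality, $V^{1/n}$ is concave under Minkowski combinations
of compact convex sets. Mixed volumes satisfy
\begin{equation}\label{AF}
V(W[k],L[n-k])^n\ge V(W)^kV(L)^{n-k}.
\end{equation}

For unit vectors $u_1,\dots,u_j$ we write $[u_1,\dots,u_j]$ for the $j$-volume
of the parallelepiped they span, and $E(u_1,\dots,u_j)$ for their common
orthogonal complement. Let $\sigma$ be a finite Borel measure on $S^{n-1}$ and
let $L_\sigma$ be the zonoid given by
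$h(L_\sigma,y)=\frac12\int|u\cdot y|\,d\sigma(u)$. With $j=n-k$, let
$\sigma_k$ be the image of the measure
$\frac1{j!}[u_1,\dots,u_j]\,d\sigma(u_1)\cdots d\sigma(u_j)$ under
$(u_1,\dots,u_j)\mapsto E(u_1,\dots,u_j)$. Then (see
\cite[Section~5.3]{Schneider})
\begin{gather}
\int V_k(W|E)\,d\sigma_k(E)=\binom nkV(W[k],L_\sigma[n-k]),\label{zon1}\\
V(L_\sigma)=\frac1{n!}\int[u_1,\dots,u_n]\,d\sigma(u_1)\cdots d\sigma(u_n).
\label{zon2}
\end{gather}
From \eqref{AF} and \eqref{zon1} we get
\begin{equation}\label{zon3}
\Lambda_k(\sigma_k)\ge\binom nkV(L_\sigma)^{(n-k)/n}.
\end{equation}

For $k=1$ the affine mass is computed by a Minkowski problem. Let $\nu$ be a
measure on lines through the origin which do not all lie in one hyperplane.
Place its mass at both unit vectors of each line, and let $K$ be a convex body
with this surface area measure. The integral in \eqref{defLambda} is then
$nV(W,K[n-1])$, so that $\Lambda_1(\nu)=nV(K)^{(n-1)/n}$.

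Next we recall what is needed from pluripotential theory; see
\cite{BT82,Dem}. We put $dd^c=\frac i\pi\partial\bar\partial$ and abbreviate
``plurisubharmonic'' to ``psh''. A function $\varphi$ on $X$ is
\emph{$\omega$-psh} if $\rho+\varphi$ is psh wherever $\omega=dd^c\rho$. For
continuous psh functions $u_1,\dots,u_n$ on an open subset of $\C^n$, the
product $dd^cu_1\wedge\dots\wedge dd^cu_n$ is a positive Radon measure which
vanishes on pluripolar sets. It is symmetric and multilinear in the $u_i$, and
weakly continuous under locally uniform convergence.

Let $\lambda$ be Lebesgue measure on $\R^n$, regarded as a measure on $\C^n$.
If $h$ is a smooth convex function on $\R^n$, a direct computation gives
\[
\big(dd^c(2\pi h(y))\big)^n=n!\det D^2h(y)\,dx\,dy,\qquad z=x+iy.
\]
The real Monge--Amp\`ere measure of $h(W,\cdot)$ is $V(W)\delta_0$. Hence, by
approximation, for every $b\in\R^n$,
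\begin{equation}\label{model}
\big(dd^c(b\cdot x+2\pi h(W,y))\big)^n=n!\,V(W)\,\lambda.
\end{equation}

If $\psi$ is a continuous $\omega$-psh function on $X$ and $Z\subset X$ is a
closed analytic set of pure dimension $k$, then
\begin{equation}\label{stokes}
\int_{Z_{\mathrm{reg}}}(\omega+dd^c\psi)^k\le\int_Z\omega^k.
\end{equation}
Indeed, for smooth $\psi$ there is equality, because integration over $Z$ is a
closed current. By Richberg's theorem, a continuous $\psi$ is a uniform limit
of smooth $\omega$-psh functions. Since total mass on $Z_{\mathrm{reg}}$ is
lower semicontinuous under weak convergence, \eqref{stokes} follows.

Finally, we use the regularized maximum $\max_\varepsilon(t_0,\dots,t_N)$ of
\cite[Lemma~I.5.18]{Dem}. It is smooth, symmetric, convex and nondecreasing in
each variable. Adding a constant to all variables adds the same constant to
its value. Consequently its partial derivatives are nonnegative with sum one,
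and it maps $\omega$-psh functions to an $\omega$-psh function. A variable
$t_j$ can be omitted whenever $t_j+2\varepsilon\le\max_{i\ne j}t_i$.

\section{The complex Monge--Amp\`ere equation with real data}

Two deeper results enter the proof of Theorem~\ref{CY}. The first replaces the
solution of the Minkowski problem. It extends Yau's solution of the Calabi
conjecture \cite{Yau}, and the work of Ko{\l}odziej \cite{Kol}, to measures on
real submanifolds. It is a special case of the main theorem of Vu \cite{Vu}.

\begin{theorem}\label{Vu}
If $g\ge0$ is continuous and compactly supported on $M$, and
$n!\int_Mg\,dx=\deg X$, then there is a continuous $\omega$-psh function
$\varphi$ on $X$ such that
\[
(\omega+dd^c\varphi)^n=n!\,g\,dx
\]
as measures on $X$.
\end{theorem}

Vu proves H\"older continuity, for $L^p$ densities with $p>1$ on $C^3$
submanifolds whose tangent spaces lie in no complex hyperplane. We need only
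continuity.

The second result is a local analogue of \eqref{AF}, due to Dinew
\cite{Dinew}.

\begin{theorem}\label{Dinew}
Let $m$ be a positive measure which vanishes on pluripolar sets. If
$u_1,\dots,u_n$ are bounded psh functions on a domain in $\C^n$ with
$(dd^cu_i)^n\ge m$ for all $i$, then
$dd^cu_1\wedge\dots\wedge dd^cu_n\ge m$.
\end{theorem}

\section{Plurisubharmonic functions and their normal bodies}

Formula \eqref{model} suggests that the solution in Theorem~\ref{Vu} has a
corner along $M$, described by a convex set of volume $g(x)$ at each point.
The theorem does not provide that much regularity. In this section we show
that an average of real translates of the solution does have such a corner,
and that averaging loses no volume.

Let $v$ be a continuous function near a point $x\in\R^n\subset\C^n$. We say
that $v$ has the \emph{normal body} $W_v(x)$ at $x$ if $W_v(x)$ is a nonempty
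compact convex set and, for some $b\in\R^n$,
\begin{equation}\label{normal}
\lim_{r\to0^+}\frac{v(x+r\xi+iry)-v(x)}{r}=b\cdot\xi+2\pi h(W_v(x),y)
\end{equation}
locally uniformly in $\xi,y\in\R^n$. Since the convergence is locally uniform,
the chain rule applies, with the following consequences.

\begin{enumerate}
\item[(a)] If $\Phi$ is a holomorphic map from a neighbourhood of $t\in\R^k$
to $\C^n$ which sends real points to real points, then
$W_{v\circ\Phi}(t)=D\Phi(t)^{\mathrm T}W_v(\Phi(t))$. Hence, for a function on
$X$, the normal body at $x\in M$ is a well-defined subset of $T_x^*M$, and the
density $V(W_v(x))\,dx$ can be computed in any chart. If $S\subset Z$ is a
real $k$-variety, then $S$ is maximally real in $Z_{\mathrm{reg}}$, and the
restriction of $v$ to $Z_{\mathrm{reg}}$ has normal body $W_v(x)|T_xS$.
\item[(b)] Adding a smooth function to $v$ translates $W_v(x)$ by a vector
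which depends continuously on $x$.
\item[(c)] If $v=F(v_1,\dots,v_N)$, where $F$ is smooth and nondecreasing in
each variable, then
$W_v(x)=\sum_j\partial_jF(v_1(x),\dots,v_N(x))\,W_{v_j}(x)$.
\end{enumerate}

The next lemma holds in every dimension $n\ge1$.

\begin{lemma}\label{density}
Let $v$ be continuous and psh on an open set $\Omega\subset\C^n$, with normal
bodies depending continuously on $x\in\Omega\cap\R^n$. Then, for every such
$x$,
\begin{equation}\label{dens1}
\lim_{r\to0^+}\frac{(dd^cv)^n(B(x,r))}{\lambda(B(x,r))}=n!\,V(W_v(x)),
\end{equation}
where $B(x,r)$ is the ball in $\C^n$. For every Borel set
$A\subset\Omega\cap\R^n$,
\begin{equation}\label{dens2}
n!\int_AV(W_v(x))\,d\lambda(x)\le(dd^cv)^n(A).
\end{equation}
\end{lemma}

\begin{proof}
The functions $v_r(z)=(v(x+rz)-v(x))/r$ are psh, and
\[
(dd^cv_r)^n(B(0,1))=r^{-n}(dd^cv)^n(B(x,r)).
\]
By \eqref{normal} and \eqref{model}, the measures $(dd^cv_r)^n$ converge
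weakly to $n!\,V(W_v(x))\lambda$. As $\lambda$ vanishes on the boundary of
$B(0,1)$, this gives \eqref{dens1}. By the differentiation theorem for Radon
measures \cite[Theorem~2.12]{Mattila}, the limit in \eqref{dens1} is the
density of the part of $(dd^cv)^n$ which is absolutely continuous with respect
to $\lambda$. This proves \eqref{dens2}.
\end{proof}

\begin{lemma}\label{smoothing}
Let $u$ be continuous and psh on $\{|z|<3\}$, with
$(dd^cu)^n\ge n!\,c\,\lambda$ for a constant $c\ge0$. For every
$\varepsilon>0$ there is a continuous psh function $v$ on $\{|z|<2\}$ with
$|v-u|<\varepsilon$, which has a normal body at every real point. Moreover,
$W_v(x)$ depends continuously on $x$, and $V(W_v(x))\ge c$.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth probability density on $\R^n$ supported in
$\{|a|<\delta\}$, where $\delta<1/4$. We average twice over \emph{real}
translations:
\[
w(z)=\int_{\R^n}u(z-a)\eta(a)\,da,\qquad
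v(z)=\int_{\R^n}w(z-a)\eta(a)\,da.
\]
These functions are continuous and psh on $\{|z|<11/4\}$ and $\{|z|<5/2\}$,
respectively. For small $\delta$ we have $|v-u|<\varepsilon$ on $\{|z|<2\}$.

We first show that $w$ has normal bodies. Write $z=x+iy$. All derivatives of
$w$ with respect to $x$ exist and are continuous in $(x,y)$. Near a given real
point we thus have $D_x^2w\le AI$ for some constant $A$. The real part of the
complex Hessian of $w$ is $\frac14(D_x^2w+D_y^2w)$, and it is nonnegative in
the sense of distributions. Since $w$ is continuous, it follows that
\[
y\mapsto w(x+iy)+\tfrac A2|y|^2
\]
is convex on a fixed ball around $y=0$, for every $x$ near the given point.
The difference quotients $(w(x+iry)-w(x))/r$ therefore converge, locally
uniformly in $y$, to a sublinear function, which we write as
$2\pi h(W_w(x),y)$. Bounded convex functions are uniformly Lipschitz on a
smaller ball, so these quotients are bounded locally uniformly in $x$. By the
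continuity of $\nabla_xw$,
\[
w(x+r\xi+iry)-w(x+iry)=r\,\xi\cdot\nabla_xw(x)+o(r),
\]
locally uniformly in $(\xi,y)$. This proves \eqref{normal} for $w$.

The same argument applies to $v$. Dominated convergence gives
\[
h(W_v(x),y)=\int_{\R^n}h(W_w(a),y)\,\eta(x-a)\,da,
\]
which is continuous in $x$ for each $y$. Pointwise convergence of support
functions implies Hausdorff convergence, so $W_v$ is continuous.

It remains to estimate the volume. Since $\lambda$ is invariant under real
translations, each function $u_a=u(\cdot-a)$, $|a|\le2\delta$, satisfies
$(dd^cu_a)^n\ge n!\,c\,\lambda$ on $\{|z|<2\}$. In particular,
$n!\,c\,\lambda$ vanishes on pluripolar sets. By multilinearity and
Theorem~\ref{Dinew}, every finite convex combination of the $u_a$ satisfies
the same inequality. As $v$ is a uniform limit of such combinations,
$(dd^cv)^n\ge n!\,c\,\lambda$. Now \eqref{dens1} gives $V(W_v(x))\ge c$.
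\end{proof}

\section{Proof of the main results}

We glue the local functions of Lemma~\ref{smoothing} into a single function on
$X$. Its normal bodies will serve for all real varieties at once.

\vspace{0.3cm}

\noindent{\it Proof of Theorem \ref{CY}.} Let $C$ be the support of $g$, which
we may assume to be nonempty. Choose a continuous, compactly supported
$g_1\ge0$ on $M$ with $g_1>g$ on $C$ and $n!\int_Mg_1\,dx=\deg X$. Then choose
$s>0$ such that $g_1>(1+s)^ng$ on $C$. By Theorem~\ref{Vu}, there is a
continuous $\omega$-psh function $\varphi$ with
$(\omega+dd^c\varphi)^n=n!\,g_1\,dx$.

By continuity and compactness, there are finitely many holomorphic charts
$z_j$ onto $\{|z|<3\}$ such that the open set $U=\bigcup_j\{|z_j|<1\}$
contains $C$, and such that the following holds in the $j$th chart. The
submanifold $M$ is $\R^n$, we have $\omega=dd^c\rho_j$ with $\rho_j$ smooth,
and, for a constant $c_j>0$,
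\begin{equation}\label{cj}
(1+s)^ng\,dx\le c_j\lambda\le g_1\,dx.
\end{equation}
Fix $\varepsilon>0$ so small that $4\varepsilon\,dd^c|z_j|^2\le s\omega$ on
$\{|z_j|\le2\}$ for every $j$. Apply Lemma~\ref{smoothing} to
$\rho_j+\varphi$, with the constants $c_j$ and $\varepsilon$, and call the
resulting function $v_j$. On $\{|z_j|<2\}$ put
\[
\varphi_j=v_j-\rho_j+4\varepsilon(2-|z_j|^2).
\]
This function is $(1+s)\omega$-psh, and
\begin{equation}\label{gap}
\varphi_j>\varphi+3\varepsilon\ \text{ if }|z_j|^2<1,\qquad
\varphi_j<\varphi-3\varepsilon\ \text{ if }|z_j|^2>3.
\end{equation}
By Lemma~\ref{smoothing}, properties (a) and (b), and \eqref{cj}, the normal
bodies of $\varphi_j$ exist, are continuous in $x$, and satisfy
\begin{equation}\label{volj}
V(W_{\varphi_j}(x))\ge(1+s)^ng(x),
\end{equation}
where volume is now measured in the Riemannian metric.

Define $\psi$ on $X$ as the regularized maximum $\max_\varepsilon$ of
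$\varphi$ and of those $\varphi_j$ which are defined at the given point. By
the second inequality in \eqref{gap}, $\varphi_j$ can be omitted near the
boundary of its domain. Hence $\psi$ is continuous and $(1+s)\omega$-psh on
all of $X$. By the first inequality in \eqref{gap}, $\varphi$ can be omitted
on $U$. Near a point $x\in U\cap M$, the function $\psi$ is thus the
regularized maximum of the $\varphi_j$ with $|z_j(x)|<2$. By (c), its normal
body is a Minkowski combination
\[
W_\psi(x)=\sum_jt_j(x)W_{\varphi_j}(x),\qquad t_j\ge0,\quad\sum_jt_j=1,
\]
with continuous coefficients. So $W_\psi$ is continuous on $U\cap M$, and
\eqref{volj} and the Brunn--Minkowski inequality give
\begin{equation}\label{volpsi}
V(W_\psi(x))\ge(1+s)^ng(x),\qquad x\in U\cap M.
\end{equation}

Now let $S\subset Z$ be a real $k$-variety. Partition $S\cap U$ into countably
many Borel sets, each contained in a chart of $Z_{\mathrm{reg}}\cap U$ in
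which $S$ is $\R^k$ and $\omega=dd^c\rho$. In each chart apply \eqref{dens2},
in dimension $k$, to the psh function $(1+s)\rho+\psi$. By (a) and (b), its
normal bodies are translates of $W_\psi(x)|T_xS$. Summing, and using
\eqref{stokes} for the form $(1+s)\omega$, we obtain
\begin{equation}\label{degpsi}
k!\int_{S\cap U}V_k(W_\psi(x)|T_xS)\,d\Hm^k(x)
\le\int_{Z_{\mathrm{reg}}}\big((1+s)\omega+dd^c\psi\big)^k\le(1+s)^k\deg S.
\end{equation}

Finally, take a continuous function $\chi:M\to[0,1]$ with compact support in
$U\cap M$ and $\chi=1$ on $C$. Put $W_x=(1+s)^{-1}\chi(x)W_\psi(x)$ on
$U\cap M$, and $W_x=\{0\}$ elsewhere. By \eqref{volpsi} and \eqref{degpsi},
these sets have the required properties. \qed

\vspace{0.3cm}

\noindent{\it Proof of Theorem \ref{main}.} The infimum in \eqref{defLambda}
may be taken over a countable dense set of convex bodies, so
$x\mapsto\Lambda_k(\nu_x)$ is a Borel function. Let $g$ and $W_x$ be as in
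Theorem~\ref{CY}. By \eqref{defLambda},
\[
\Lambda_k(\nu_x)\,g(x)^{k/n}\le\int V_k(W_x|E)\,d\nu_x(E).
\]
Multiply by $|f(x)|$ and integrate. Using \eqref{field} with
$F(x,E)=|f(x)|V_k(W_x|E)$, and then \eqref{degbound}, we find
\begin{equation}\label{dual}
\int_M|f|\,\Lambda_k(\nu_x)\,g^{k/n}\,dx\le
\frac1{k!}\int_{\A}\deg S_a\,\sup_{S_a}|f|\,d\mu(a).
\end{equation}
Here $g^{k/n}$ is an arbitrary nonnegative, continuous, compactly supported
function whose $L^{n/k}$ norm is less than $(\deg X/n!)^{k/n}$. By duality,
density and Fatou's lemma, the supremum of the left side of \eqref{dual} is
\[
(\deg X/n!)^{k/n}\,\big\|f\Lambda_k(\nu_x)\big\|_{\frac n{n-k}}.
\]
This proves \eqref{mainineq}.

We turn to equality in $\R^n$. Let $\theta(u,t)$ be a continuous, compactly
supported probability density on $S^{n-1}\times\R$, where $(u,t)$ stands for
the hyperplane $\{x\cdot u=t\}$. Put $j=n-k$. Let $\A$ be the set of
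$j$-tuples of hyperplanes with linearly independent normals, let $S_a$ be the
intersection of the tuple $a$, and let $\mu$ be $1/j!$ times the product
measure. Then $\mu(\A)=1/j!$. The map $x\mapsto(x\cdot u_1,\dots,x\cdot u_j)$
has Jacobian $[u_1,\dots,u_j]$. By the coarea formula, equality therefore
holds in \eqref{field} for
\[
\nu_x=(\sigma^x)_k,\qquad d\sigma^x(u)=\theta(u,u\cdot x)\,du,
\]
in the notation of Section~2. From \eqref{zon2} and the substitution
$t_i=x\cdot u_i$, $1\le i\le n$, we get
\[
\int_{\R^n}V(L_{\sigma^x})\,dx
=\frac1{n!}\left(\int_{S^{n-1}}\int_\R\theta(u,t)\,dt\,du\right)^n=\frac1{n!}.
\]
Hence, by \eqref{zon3},
\[
\big\|\Lambda_k(\nu_x)\big\|_{\frac n{n-k}}\ge\binom nk(n!)^{-(n-k)/n}
=\frac{(n!)^{k/n}}{k!}\,\mu(\A).
\]
So there is equality in \eqref{mainineq} for $f=1$.

Now let $d\ge1$. Consider real homogeneous polynomials $P(t,x)$ of degree $d$
on $\R\times\R^{n+1}$ which are monic in $t$ and have $d$ distinct real roots
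$t$ for each real $x\ne0$. They form an open set, which contains
$t^{d-2\lfloor d/2\rfloor}\prod_{1\le i\le d/2}(t^2-i|x|^2)$. We can thus
choose such a $P$ for which $X=\{P=0\}\subset\CP^{n+1}$ is smooth. Let
$\omega$ be the restricted Fubini--Study form, so that $\deg X=d$. The
projection $p:X\to\CP^n$, $[t:x]\mapsto[x]$, is locally biholomorphic along
$M=p^{-1}(\R^n)$, and $M$ consists of $d$ disjoint copies of $\R^n$. The
preimage of a $k$-plane is a real $k$-variety of degree $d$. Pulling back the
Euclidean metric and the extremal family above multiplies both sides of
\eqref{mainineq} by $d^{(n-k)/n}$, so equality persists. \qed

\section{Applications of the affine Sobolev principle}

Each lower bound for projection volumes of convex bodies now yields a global
inequality. We give several examples.

\vspace{0.4cm}

{\it Kakeya inequalities for slabs}

\vspace{0.2cm}

\noindent{\it Proof of Corollary \ref{slabs}.} Apply Theorem~\ref{main} with
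$f=1$ to the planes $y+E_i$, $y\in A_i$, with the measures $c_i\,dy$. By
Fubini's theorem, $\nu_x=\sum_ic_i1_{T_i}(x)\delta_{E_i}$ is a direction
field, and the inequality follows.

To see that the constant is optimal, take unit vectors $u_1,\dots,u_N$, any
$n$ of which are independent, and put $H_i=\{|x\cdot u_i|\le1/2\}$. For each
set $I$ of $n-k$ indices, let $T_I=\bigcap_{i\in I}H_i$ and
$c_I=[u_i:i\in I]$. The cross-section of $T_I$ has volume $1/c_I$, so the sum
on the right of the inequality equals $\binom N{n-k}$. We have
$\nu_x=(\sigma^x)_k$ with $\sigma^x=\sum_i1_{H_i}(x)\delta_{u_i}$, and
$\int V(L_{\sigma^x})\,dx=\binom Nn$ by \eqref{zon2}. In view of \eqref{zon3},
the best constant is at least
\[
\binom nk\binom Nn^{(n-k)/n}\binom N{n-k}^{-1},
\]
which tends to $(n!)^{k/n}/k!$ as $N\to\infty$. \qed

\vspace{0.4cm}

{\it Sharp Radon transform inequalities}

\vspace{0.2cm}

Let $dE$ be the invariant probability measure on the Grassmannian. Confirming
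a conjecture of Lutwak, Milman and Yehudayoff \cite{MY} proved that every
convex body $W$ satisfies
\begin{equation}\label{MY}
\left(\int V_k(W|E)^{-n}\,dE\right)^{-1/n}\ge
\kappa_k\left(\frac{V(W)}{\kappa_n}\right)^{k/n}.
\end{equation}
For $k=n-1$ this is the Petty projection inequality, on which Zhang's affine
Sobolev inequality rests.

\begin{corollary}\label{radon}
If $d\nu_x(E)=\phi(x,E)\,dE$ is a direction field of a family of real
$k$-varieties, then
\[
\left\|\left(\int\phi(x,E)^{\frac n{n+1}}\,dE\right)^{\frac{n+1}n}
\right\|_{\frac n{n-k}}
\le\frac1{k!\,\kappa_k}\left(\frac{n!\,\kappa_n}{\deg X}\right)^{k/n}
\int_{\A}\deg S_a\,d\mu(a).
\]
\end{corollary}

\begin{proof}
By H\"older's inequality,
\[
\int V_k(W|E)\,\phi(x,E)\,dE\ge
\left(\int\phi(x,E)^{\frac n{n+1}}\,dE\right)^{\frac{n+1}n}
\left(\int V_k(W|E)^{-n}\,dE\right)^{-1/n}.
\]
Together with \eqref{MY}, this bounds $\Lambda_k(\nu_x)$ from below. Now apply
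Theorem~\ref{main}.
\end{proof}

For instance, take the $k$-planes of $\R^n$ with the measure
$G(y+E)^{(n+1)/n}\,dy\,dE$, $y\in E^\perp$, where $G\ge0$ is bounded and
compactly supported. Then $\phi(x,E)=G(x+E)^{(n+1)/n}$, and
Corollary~\ref{radon} bounds the adjoint of the $k$-plane transform. By
duality,
\[
\int\!\!\int_{E^\perp}\left|\int_{y+E}f\,d\Hm^k\right|^{n+1}dy\,dE\le
\frac{(n!\,\kappa_n)^k}{(k!\,\kappa_k)^n}\,\|f\|_{\frac{n+1}{k+1}}^{n+1}.
\]
This is the inequality of Christ \cite{Christ} and Drouot \cite{Drouot} with
its optimal constant. In particular, Corollary~\ref{radon} is sharp in $\R^n$.

\vspace{0.4cm}

{\it Kakeya--Brascamp--Lieb inequalities}

\vspace{0.2cm}

Let $1\le k_1,\dots,k_m\le n-1$ and put $q=n/(k_1+\dots+k_m)$, so that $qm>1$.
For subspaces $E_j$ of dimension $k_j$ define
\[
\tau(E_1,\dots,E_m)=\inf_W\ V(W)^{-1/q}\prod_{j=1}^mV_{k_j}(W|E_j).
\]
Let $\mathrm{BL}$ be the Brascamp--Lieb constant of the projections onto the
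$E_j$, with all exponents equal to $q$. Testing on characteristic functions
shows that $\tau\ge\mathrm{BL}^{-1/q}$. When $q=1$, the number
$\mathrm{BL}^{-1}$ is the determinant $|E_1\wedge\dots\wedge E_m|$ formed from
orthonormal bases of the $E_j$.

\begin{corollary}\label{KBL}
For $1\le j\le m$, let $(\nu_x^j)$ be a direction field of a family of real
$k_j$-varieties with total degree $N_j=\int\deg S_a\,d\mu_j(a)$. Then
\[
\int_M\left(\int\tau\,d\nu_x^1\cdots d\nu_x^m\right)^{\frac q{qm-1}}dx\le
\left(\frac{n!}{\deg X}\prod_{j=1}^m\Big(\frac{N_j}{k_j!}\Big)^q
\right)^{\frac1{qm-1}}.
\]
\end{corollary}

\begin{proof}
Denote the inner integral by $G(x)$. With $g$ and $W_x$ as in
Theorem~\ref{CY}, put $A_j(x)=\int V_{k_j}(W_x|E)\,d\nu_x^j(E)$. Then
$G\,g^{1/q}\le A_1\cdots A_m$. By \eqref{field} and \eqref{degbound},
$\int_MA_j\,dx\le N_j/k_j!$. H\"older's inequality gives
\[
\int_MG^{1/m}g^{1/(qm)}\,dx\le\prod_{j=1}^m(N_j/k_j!)^{1/m}.
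\]
Taking the supremum over $g$, as after \eqref{dual}, we obtain
\[
\|G^{1/m}\|_{\frac{qm}{qm-1}}\le
\left(\frac{n!}{\deg X}\right)^{1/(qm)}\prod_{j=1}^m(N_j/k_j!)^{1/m},
\]
which is the assertion.
\end{proof}

In $\R^n$, the translates of a real variety $S_j$ by the points of the unit
cube $Q$ have $N_j=\deg S_j$ and the direction field
$\nu_x^j=\int_{S_j\cap(x-Q)}\delta_{T_yS_j}\,d\Hm^{k_j}(y)$. For
$k_1+\dots+k_m=n$, Corollary~\ref{KBL} thus gives R.~Zhang's multilinear
Kakeya theorem for varieties \cite{RZhang}, in integral form, with the
constant
\[
\left(\frac{n!}{k_1!\cdots k_m!}\right)^{1/(m-1)}.
\]
Constants of this form occur in the discrete theorem on joints of varieties of
Tidor, Yu, and Zhao \cite{TYZ}.

\vspace{0.4cm}

{\it Asymmetric Sobolev inequalities with varying directions}

\vspace{0.2cm}

We close by returning to the one-sided derivatives
$\mathrm D_u^+f=\max\{u\cdot\nabla f,0\}$ of \cite{HSX}. Consider a family of
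oriented real algebraic curves in $\R^n$ of degree at most $d$, each a
properly embedded copy of $\R$. Suppose that finite measures $\nu_x$ on
$S^{n-1}$ satisfy \eqref{field} with equality, with unit tangent vectors in
place of tangent lines. We write $\Lambda_1(\nu_x)$ for the affine mass of the
induced measure on lines.

\begin{corollary}\label{sobolev}
For every compactly supported $f\in C^1(\R^n)$,
\[
\big\|f\,\Lambda_1(\nu_x)\big\|_{\frac n{n-1}}\le
d\,(n!)^{1/n}\int_{\R^n}\int_{S^{n-1}}\mathrm D_u^+f(x)\,d\nu_x(u)\,dx.
\]
For $d=1$ the constant is best possible.
\end{corollary}

\begin{proof}
Since $f$ vanishes near both ends of each curve, its total ascent along the
curve is at least the supremum of $|f|$ there. So the inequality follows from
Theorem~\ref{main}. For optimality, take an extremal family of lines from
Theorem~\ref{main}, with both orientations equally weighted. Let $f$ be
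nonnegative, radially nonincreasing and equal to one on a ball of radius $R$.
Its total ascent along any line is at most one, and the ratio of the two sides
tends to one as $R\to\infty$.
\end{proof}

The choice of $X$ matters even when $M=\R^n$. Let $\phi_i\ge0$ be an
integrable function of the variables other than $x_i$, with
$a_i=1/\|\phi_i\|_1<\infty$. Take $X=(\CP^1)^n$, with area $a_i$ for the $i$th
factor. Then $\deg X=n!\,a_1\cdots a_n$, and lines parallel to $e_i$ have
degree $a_i$. Weighting these lines by $\phi_i$ gives
$\Lambda_1(\nu_x)=n(\phi_1\cdots\phi_n)^{1/n}$, since the volume of a convex
body is at most the product of its coordinate widths, with equality for boxes.
Theorem~\ref{main} becomes
\[
\big\|(\phi_1\cdots\phi_n)^{1/n}\big\|_{\frac n{n-1}}\le
\prod_{i=1}^n\|\phi_i\|_1^{1/n}.
\]
This is the Loomis--Whitney--Gagliardo inequality behind the classical Sobolev
inequality, again with its optimal constant.

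\end{document}
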